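\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\SCL}{SCL}
\DeclareMathOperator{\RS}{RS}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\poly}{poly}

\title{On the Quantum Query Complexity of\\ Optimal Polynomial Intersection}
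\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{Optimal Polynomial Intersection (OPI)}, one is given lists $S_1,\dots,S_m\subseteq\F_q$ and points $a_1,\dots,a_m\in\F_q$, and seeks a polynomial of degree less than $Rm$ whose value at $a_i$ falls in $S_i$ as often as possible. For lists of density $\rho$, the best quantum algorithms, which descend from \emph{Decoded Quantum Interferometry (DQI)}, satisfy a fraction $\SCL_\rho(R)$ of the constraints, given by a \emph{semicircle law}. Much better solutions are now known to exist. Can a quantum algorithm find them?

We show that it cannot, when the lists are accessed through a membership oracle. For all $R,\rho\in(0,1)$ and $\eps>0$, we give explicit evaluation points, with $\log q=\poly(m)$, for which the fraction $\SCL_\rho(R)-\eps$ is reached in quantum polynomial time on worst-case lists, while reaching $\SCL_\rho(R)+\eps$ takes $\exp(\Omega(\sqrt{m/\log m}))$ quantum queries, even on random lists. For almost all evaluation points over sufficiently large prime fields, the query complexity jumps at the same place from $O(m)$ to $2^{\Omega(m)}$. On the same instances, classical algorithms cannot beat Prange's algorithm.

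The main step applies to every list-recoverable code: up to a factor controlled by list recovery, no adaptive quantum algorithm succeeds more often than an idealized DQI state.
\end{abstract}

\section{Introduction}

Optimal Polynomial Intersection asks for a low-degree polynomial that passes through as many as possible of a given collection of sets. It is a leading candidate for a superpolynomial quantum speedup in approximate optimization.

\begin{problem}[Optimal Polynomial Intersection]
Let $a_1,\dots,a_m\in\F_q$ be distinct and let $n\le m$. The input consists of lists $S_1,\dots,S_m\subseteq\F_q$. The goal is to output $Q\in\F_q[X]$ with $\deg Q<n$ whose \emph{satisfaction ratio}
\[
s(Q):=\frac1m\,|\{i: Q(a_i)\in S_i\}|
\]
is as large as possible.
\end{problem}

We fix a rate $R\in(0,1)$ and a list density $\rho\in(0,1)$, put $n=\lfloor Rm\rfloor$, and let $m\to\infty$. Prange's classical algorithm satisfies $n$ constraints by interpolation and leaves the rest to chance, which gives the ratio $\rho+(1-\rho)R$. Quantum algorithms are measured against the \emph{semicircle law}
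\begin{equation}\label{eq:scl}
\SCL_\rho(\alpha):=\begin{cases}
\big(\sqrt{\rho(1-\alpha)}+\sqrt{(1-\rho)\alpha}\,\big)^2&\text{if }\alpha\le 1-\rho,\\
1&\text{if }\alpha\ge1-\rho.
\end{cases}
\end{equation}
The DQI algorithm of Jordan et al.~\cite{dqi} reaches $\SCL_\rho(R/2)$. Sun and Wootters~\cite{SWa} asked whether this is optimal, and showed that at high rates better solutions exist for worst-case lists. After rapid progress~\cite{HY,Jo}, the best algorithm now reaches $\SCL_\rho(R)-\eps$ over prime fields~\cite{SWb}. It runs in time $\poly(m,\log q)$ given a membership oracle for the lists.

The existential results have gone much further. For most evaluation points over large prime fields, all lists of density $\rho$ admit a perfect solution, at every positive rate~\cite{SWb}. What remains of the question of optimality is therefore its algorithmic half, which is posed explicitly in~\cite{SWb}.

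\begin{question}\label{q:main}
What is the best satisfaction ratio that an efficient quantum algorithm can reach for OPI? In particular, can any quantum algorithm beat $\SCL_\rho(R)$?
\end{question}

The known algorithms stop at $\SCL_\rho(R)$ because they decode the dual code, and they already do so up to its list-decoding capacity. This is a limit of one method. It says nothing about algorithms that query adaptively, decode from quantum states, or do not decode at all. To our knowledge, the strongest earlier quantum query lower bound for a problem of this kind is $\Omega(m)$~\cite{QB}.

\paragraph{Our contributions.}
\begin{itemize}
\item We answer Question~\ref{q:main} in the membership-oracle model. At every rate and every density, there are evaluation points for which $\SCL_\rho(R)$ is the exact threshold between polynomial and superpolynomial quantum complexity.
\item We prove a general quantum query lower bound for finding a codeword with prescribed behavior under a random oracle. It applies to every code and every winning condition, including the problem of Yamakawa and Zhandry~\cite{YZ}.
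\item To apply this bound to OPI, we construct ordinary (unfolded) Reed--Solomon codes that are list-recoverable up to capacity from subexponentially large input lists. They also give a superpolynomial oracle separation between quantum and classical algorithms for unfolded OPI at constant rate.
\end{itemize}

\subsection{Main Results}

An algorithm accesses the lists through the membership oracle
$\ket{i,y,b}\mapsto\ket{i,y,b\oplus\one_{S_i}(y)}$.
Our lower bounds count queries only and allow unlimited computation. We say that the lists \emph{have density $\rho$} if $\big||S_i|/q-\rho\big|\le q^{-1/3}$ for all $i$. \emph{Random lists} are obtained by placing each $y\in\F_q$ in each $S_i$ independently with probability $\rho$. By Hoeffding's inequality they have density $\rho$ with probability $1-o(1)$, so lower bounds for random lists are also worst-case lower bounds.

\begin{theorem}[Main theorem; explicit points]\label{thm:explicit}
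Fix $R,\rho,\eps\in(0,1)$ and a prime $p$. There is $c>0$ such that, for all large $m$, one can construct in time $\poly(m)$ a field $\F_q$ of characteristic $p$ with $\log q=\poly(m)$, and evaluation points $a_1,\dots,a_m\in\F_q$, for which the following hold.
\begin{enumerate}
\item A quantum algorithm with $O(m)$ queries and $\poly(m)$ running time outputs, for all lists of density $\rho$, a polynomial with $s(Q)\ge\SCL_\rho(R)-\eps$ with probability at least $2/3$.
\item On random lists, every quantum algorithm with at most $\exp(c\sqrt{m/\log m})$ queries achieves $s(Q)\ge\SCL_\rho(R)+\eps$ with probability at most $e^{-cm}$.
\item On random lists, every classical algorithm with at most $\exp(c\sqrt{m/\log m})$ queries achieves $s(Q)\ge\rho+(1-\rho)R+\eps$ with probability at most $e^{-cm}$.
\end{enumerate}
\end{theorem}

Thus no quantum algorithm for OPI with $\poly(m,\log q)$ queries beats the semicircle law. If we let the field be much larger, the lower bound becomes exponential, and it holds for typical points over prime fields.

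\begin{theorem}[Main theorem; prime fields]\label{thm:prime}
Fix $R,\rho,\eps\in(0,1)$. There is $c>0$ such that the following holds for all large $m$, all primes $p\ge 2^{2^m}$, and all but a $p^{-1/2}$ fraction of tuples $(a_1,\dots,a_m)\in\F_p^m$. Item~1 of Theorem~\ref{thm:explicit} holds, apart from the running time, and items~2 and~3 hold for algorithms with at most $e^{cm}$ queries.
\end{theorem}

In particular, perfect solutions need exponentially many queries on these instances when $R+\rho<1$. When $R+\rho>1$, the algorithm of~\cite{SWb} finds them.

Both theorems come from a bound that holds for any code $C\subseteq\Sigma^m$ over a finite alphabet, with random lists $S_i\subseteq\Sigma$. Call an element of $[m]\times\Sigma$ a \emph{site}, and identify a codeword $c$ with its set of sites $\{(i,c_i):i\in[m]\}$. Define the list-recovery function
\[
L_C(d,T):=\max_{Z\subseteq[m]\times\Sigma,\ |Z|\le T}\ |\{c\in C:|c\cap Z|\ge d\}|.
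\]
For a set $W\subseteq\{0,1\}^m$ of winning patterns, define
\begin{equation}\label{eq:omega}
\omega_d(W):=\max_{g\ne0,\ \deg g\le d}\ \frac{\E[\,|g(w)|^2\,\one_W(w)\,]}{\E[\,|g(w)|^2\,]},
\end{equation}
where $g$ is a multilinear polynomial and $w$ has independent Bernoulli$(\rho)$ coordinates. DQI samples a solution whose amplitude is a low-degree polynomial in its pattern of satisfied constraints. So $\omega_d(W)$ is the success probability of an idealized DQI of degree $d$, one that meets no decoding errors.

\begin{theorem}[General lower bound]\label{thm:general}
Let $C\subseteq\Sigma^m$, let $W\subseteq\{0,1\}^m$, and let $d\ge0$ be an integer. If a quantum algorithm makes $T$ queries to random lists and outputs $c\in C$, then
\[
\Pr\big[(\one_{S_1}(c_1),\dots,\one_{S_m}(c_m))\in W\big]\le\Big(1+2T\sqrt{L_C(d,T)}\Big)^2\,\omega_d(W).
\]
\end{theorem}

\begin{remark}\label{rem:exist}
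Our hard instances have perfect solutions. Let $N$ be the number of these for random lists, and let $z(Q)$ count the roots of $Q$ among the $a_i$. For uniform $Q$ of degree less than $n$,
\[
\frac{\E[N^2]}{\E[N]^2}=\E\big[\rho^{-z(Q)}\big]=\sum_{I\subseteq[m]}(1/\rho-1)^{|I|}q^{-\min(|I|,n)}\le e^{m/(\rho q)}+\rho^{-m}q^{-n}.
\]
This tends to $1$ when $q/m\to\infty$, and then $N>0$ with probability $1-o(1)$. For example, take $\rho=1/2$ and $R=1/4$. The classical threshold is $0.625$, the original DQI reaches $0.830\ldots$, the quantum threshold is $0.933\ldots$, and the optimum is $1$.
\end{remark}

\subsection{Technical Overview}

\subsubsection{Why the semicircle law is a barrier}
The classical argument is that few codewords ever have $d$ of their sites queried, and that the other sites of those codewords are still random. A quantum analogue of the set of queried sites is the Fourier support of the state as a function of the oracle~\cite{Zha}. But a quantum algorithm can remove sites from this set, and it can bias a codeword while recording only part of it. DQI gains its advantage in this way, so the classical argument cannot carry over as it stands.

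We attach two projectors to each codeword $c$. The first tests whether $c$ wins. It commutes with every query, but there are far too many winning codewords to sum over. The second tests whether more than $d$ sites of $c$ are recorded. Few codewords pass this test, but it does not commute with queries. The \emph{product} of the two has both good properties. It is within $\sqrt{\omega_d(W)}$ of the first projector, so it nearly commutes with queries, and it vanishes unless $c$ is heavily recorded. Summing over all codewords gives a potential that each query changes very little.

For a code that is list-recoverable up to capacity we may take $d$ just above $Rm$. An uncertainty principle then shows that $\omega_d(W)$ is exponentially small once $W$ asks for more than $\SCL_\rho(d/m)$.

\subsubsection{List recovery without folding}
We need $L_C(d,T)$ to be subexponential in $m$ for superpolynomial $T$. We split the evaluation points into a constant number of blocks. For each block there is a subfield that contains all the other points, and over which the points of the block have high degree. Over this subfield, a polynomial becomes a vector of polynomials. Interpolation at the points outside the block shows that the list of such vectors has a small Hilbert function. Each site inside the block splits the list in two, and one of the two parts has a Hilbert function smaller by a constant factor. So every member of the list can be singled out by a short sequence of sites.

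Prime fields have no subfields. There we prove an entropy inequality for algebraically independent points, and then specialize it.

\subsection{Related Work}

\subsubsection{Algorithms and existence of solutions}
DQI~\cite{dqi} and the algorithm of Yamakawa and Zhandry~\cite{YZ} both build on Regev's reduction~\cite{Reg}. Chailloux and Tillich~\cite{CT} used soft decoders to go beyond unique decoding on average. Horinaga and Yamakawa~\cite{HY} and Jo~\cite{Jo} improved on DQI in the worst case. Sun and Wootters~\cite{SWb} reached $\SCL_\rho(R)$ over prime fields using the capacity-achieving decoders that originate in~\cite{BCPZZ}. The value attained in item~1 of Theorem~\ref{thm:explicit} is theirs. We give a short analysis in Section~\ref{sec:algorithm} because we need it over extension fields.

The existential question is linked by~\cite{SWa} to the local leakage resilience of Shamir's scheme, which Zhang, Wang and Kong~\cite{ZWK} have now established at every positive rate. Theorem~\ref{thm:prime} shows that the existential results at low rates have no counterpart with $\poly(m)$ queries.

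\subsubsection{Lower bounds}
Classical query lower bounds from list recovery go back to~\cite{YZ}, and Lemma~\ref{lem:classical} follows that argument. Kramer et al.~\cite{KGJES} determined the classical threshold for balanced folded OPI. For unfolded OPI, \cite{SWb} gives a quantum--classical separation at rate $1/\mathrm{polylog}(m)$, for a different ensemble of lists. General Max-LINSAT is NP-hard to approximate~\cite{KSE}, but that result does not cover OPI.

On the quantum side, \cite{QB} shows that the Yamakawa--Zhandry problem needs $\Omega(m)$ quantum queries even when many classical queries are allowed. It uses a quantity like~\eqref{eq:omega} with $d$ equal to the number of quantum queries. In Theorem~\ref{thm:general}, $d$ need not grow with the number of queries. List recovery is also used against quantum algorithms in work on certified randomness~\cite{KRT,CKMRST}, to show that the output of a successful algorithm is unpredictable. Our proof uses Zhandry's view of recorded queries~\cite{Zha} and a progress measure in the tradition of~\cite{BBBV}. For $\rho=1/2$, the threshold in our uncertainty principle appears in work of Polyanskiy and Samorodnitsky~\cite{PS}.

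\subsubsection{List recovery}
Parvaresh--Vardy codes and folded Reed--Solomon codes can be list-recovered from very large lists~\cite{PV,GR,GUV}, which is why~\cite{YZ,KGJES} use folding. Our interpolation step is of the same kind. Evaluation points in a subfield were used by Guruswami and Xing~\cite{GX}, who then pass to a subcode. Our splitting step resembles the determinant method of Bombieri and Pila~\cite{BP}, and our decoder prunes an affine space as in~\cite{KRSW}.

For random points, Brakensiek, Chen, Dhar and Zhang~\cite{BCDZ} obtained polynomial list-recovery bounds from Brascamp--Lieb inequalities. We follow their route, and supply the dimension inequality needed for exponentially large lists. Its proof tracks spans over a rational function field, as in~\cite{LMS}. See also~\cite{HS} for random linear codes of low rate.

\subsection{Discussion and Open Problems}
Our lower bounds are query bounds. When $q=\poly(m)$, an algorithm can read its whole input, so they do not give superpolynomial hardness in that regime. They do show that a method beating $\SCL_\rho(R)$ there cannot extend to all fields with $\poly(m,\log q)$ queries, as DQI does.

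Some condition on the evaluation points is necessary. If they lie in a subfield of size $\Theta(m^2)$, an algorithm can query every site over that subfield, and by Remark~\ref{rem:exist} it will see a perfect solution. Prime fields have no such obstruction. However, Theorem~\ref{thm:prime} needs $\log p$ to be exponential in $m$, so it does not rule out $\poly(m,\log p)$ queries.

\begin{question}
Does a superpolynomial lower bound above $\SCL_\rho(R)$ hold over prime fields with $\log p=\poly(m)$?
\end{question}

By Theorem~\ref{thm:general}, it would suffice to find Reed--Solomon codes over such fields with $L_C((R+\eta)m,T)=e^{o(m)}$ for every fixed $\eta>0$ and some superpolynomial $T$.

\section{Preliminaries}

\subsection{Coding Theory}
For distinct points $a=(a_1,\dots,a_m)$, the Reed--Solomon code $\RS(a,k)$ consists of the vectors $(Q(a_i))_i$ with $\deg Q<k$. We identify $Q$ with its codeword. We write $|y|$ for Hamming weight. The dual of $\RS(a,n)$ is $\RS(a,m-n)$ with each coordinate multiplied by an efficiently computable nonzero scalar. In particular, its nonzero words have weight greater than $n$. The next fact follows by constant row operations.

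\begin{fact}\label{fact:det}
If a square matrix of polynomials in $X$ has corank $u$ at $X=a$, then its determinant is divisible by $(X-a)^u$.
\end{fact}

\subsection{An Entropy Inequality}
We use the entropic form of the discrete Brascamp--Lieb inequality~\cite{CDKSY,BCDZ}. We recall the standard proof to make clear that it works over any field.

\begin{lemma}\label{lem:BL}
Let $\pi_1,\dots,\pi_m$ be linear maps defined on a finite-dimensional vector space $V$. Suppose $s_i\ge0$ and $\dim V'\le\sum_is_i\dim\pi_iV'$ for every subspace $V'$. Then $H(Y)\le\sum_is_iH(\pi_iY)$ for every finitely supported random variable $Y$ in $V$.
\end{lemma}
\begin{proof}
We induct on $\dim V$, the case $V=0$ being trivial. The admissible $s$ form a polyhedron in the nonnegative orthant, and the right side is minimized at a vertex. So let $s$ be a vertex. If no subspace $0\ne V'\ne V$ gives equality in the hypothesis, then exactly one $s_i$ is nonzero. The hypothesis then forces $\pi_i$ to be injective and $s_i\ge1$, and we are done. If some such $V'$ gives equality, then the hypothesis holds both for $V'$ and for the induced maps $V/V'\to\pi_iV/\pi_iV'$. By induction,
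\begin{align*}
H(Y)&=H(Y+V')+H(Y\mid Y+V')\\
&\le\sum_is_i\big(H(\pi_iY+\pi_iV')+H(\pi_iY\mid Y+V')\big)\le\sum_is_iH(\pi_iY).\qedhere
\end{align*}
\end{proof}

\subsection{Notation and Conventions}
We write $[m]=\{1,\dots,m\}$, and $H$ is Shannon entropy. Logarithms are natural unless a base is shown. Norms of operators are operator norms. Throughout, $m$ is large in terms of the fixed parameters, on which implicit constants and the degrees of polynomial bounds may depend. All $o(1)$ terms are uniform over the lists.

\section{Attaining the Semicircle Law}\label{sec:algorithm}
We first show that DQI with a list decoder reaches the semicircle law for worst-case lists over every finite field. That small lists allow unique decoding of random errors is known for symmetric noise~\cite{PSW}. Our noise depends on the lists and need not be symmetric, and we handle it with an entropy argument.

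\begin{proposition}\label{prop:alg}
Fix $0<\alpha<\min\{R,1-\rho\}$ and $\beta\in(\alpha,R)$. Let $C=\RS(a,n)$, and suppose that every coset of $C^\perp$ has at most $L=e^{o(m)}$ vectors of weight at most $\beta m$. Then a quantum algorithm with $O(m)$ queries achieves $\E[s(Q)]\ge\SCL_\rho(\alpha)-o(1)$ for all lists of density $\rho$. If these vectors can be listed deterministically in time $\poly(m,\log q)$, then the algorithm runs in time $\poly(m,\log q)$.
\end{proposition}
\begin{proof}
\emph{Step 1: the initial state.} Let $s=\SCL_\rho(\alpha)\in(\rho,1)$. Let $\phi_i\in\mathbb R^{\F_q}$ be the unit vector proportional to $\sqrt{s/\rho}$ on $S_i$ and to $\sqrt{(1-s)/(1-\rho)}$ off $S_i$. Its squared mass on $S_i$ is $s+o(1)$. To prepare it, start from the uniform superposition, query, rotate an ancilla according to the answer, query again to erase the answer, and measure the ancilla. An attempt succeeds with probability at least $\rho-o(1)$. So $O(m)$ queries prepare $\phi=\bigotimes_i\phi_i$ with probability $1-o(1)$.

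Fix a nontrivial additive character $\zeta$ of $\F_q$, and write $\phi_i(y)=q^{-1/2}\sum_z\wh\phi_i(z)\zeta(zy)$. By~\eqref{eq:scl},
\[
\wh\phi_i(0)=\sqrt{s\rho}+\sqrt{(1-s)(1-\rho)}+o(1)=\sqrt{1-\alpha}+o(1).
\]
For some constant $\gamma>0$ the function $\phi_i-\gamma q^{-1/2}$ is nonnegative. Hence $|\wh\phi_i(z)|\le\wh\phi_i(0)-\gamma$ for $z\ne0$, and
\begin{equation}\label{eq:gap}
|\wh\phi_i(z)|^2\le\wh\phi_i(0)^2-\gamma^2\qquad(z\ne0).
\end{equation}

\emph{Step 2: most errors are isolated.} Let $e\in\F_q^m$ have independent coordinates with laws $|\wh\phi_i|^2$. Fix $\tau>0$ with $3\tau\le\min\{\gamma^2R,\beta-\alpha\}$, and put $w=(\alpha+\tau)m$. Let $G$ be the set of $e$ such that $|e|\le w$ and $|e+y|>w+1$ for all nonzero $y\in C^\perp$. We claim that $\Pr[e\in G]=1-o(1)$.

Since $\E|e|=(\alpha+o(1))m$, we have $|e|\le w$ with probability $1-o(1)$. Let $Y=Y(e)$ be the first nonzero $y\in C^\perp$ with $|e+y|\le w+1$, in some fixed order, and let $Y=0$ if there is none. A fixed nonzero $y\in C^\perp$ has weight greater than $Rm$, so~\eqref{eq:gap} gives $\E|e+y|\ge(\alpha+3\tau-o(1))m$. By Hoeffding's inequality, $\Pr[Y=y]\le \exp(-2\tau^2m)$. Therefore
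\[
H(Y)\ge2\tau^2m\,\Pr[Y\ne0].
\]
Now split $e$ into $\lceil1/\tau\rceil$ blocks $e^{(j)}$, each of length at most $\tau m+1$. Let $e'$ be $e$ with block $j$ set to zero. If $Y\ne0$ then $|e'+Y|\le\beta m$, so $e'$ leaves at most $L+1$ possibilities for $Y$. The blocks are independent, so the chain rule for mutual information gives
\[
H(Y)=\sum_jI\big(Y;e^{(j)}\mid e^{(<j)}\big)\le\sum_jI\big(Y;e^{(j)}\mid e^{(\ne j)}\big)\le\lceil1/\tau\rceil\log(L+1)=o(m).
\]
Thus $\Pr[Y\ne0]=o(1)$, which proves the claim.

\emph{Step 3: interference.} Let $B$ be the $m\times n$ Vandermonde generator matrix of $C$. From $\phi$, a Fourier transform and a syndrome computation give $\sum_e\wh\phi(e)\ket e\ket{B^\top e}$. Whenever the syndrome belongs to a unique vector of weight at most $w$, subtract that vector from the first register. This uses the list decoder and no queries. By Step 2 the result is within $o(1)$ of $\ket0\sum_{e\in G}\wh\phi(e)\ket{B^\top e}$. An inverse Fourier transform on the second register turns the latter vector into
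\[
\ket0\; q^{-n/2}\sum_{x\in\F_q^n}F(Bx)\ket x,\qquad F(v):=\sum_{e\in G}\wh\phi(e)\zeta(\langle e,v\rangle).
\]
We measure $x$ and output the polynomial with these coefficients. Up to $o(1)$, constraint $i$ holds with probability $\E_{v\in C}[\,|F(v)|^2\one_{S_i}(v_i)\,]$.

Every frequency of $v\mapsto|F(v)|^2\one_{S_i}(v_i)$ has the form $y=e-e'+z$ with $e,e'\in G$ and $|z|\le1$. Then $|e'+y|\le w+1$, so $y$ is not a nonzero word of $C^\perp$. Hence this function has the same average over $C$ as over $\F_q^m$. Finally, $q^{-m/2}F$ is within $o(1)$ of $\phi$ in $\ell^2$, so this average is $s+o(1)$.
\end{proof}

\section{The Semicircle Law Is a Barrier}

\subsection{The General Bound}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $f(i,y)=\one_{S_i}(y)$, so that the bits $f(z)$ are independent Bernoulli$(\rho)$ variables. Let $\mc F$ be the $L^2$ space of complex functions of $f$. It has the orthonormal basis
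\[
\chi_Z(f)=\prod_{z\in Z}\frac{f(z)-\rho}{\sqrt{\rho(1-\rho)}},\qquad Z\subseteq[m]\times\Sigma.
\]
By deferring measurements, we may assume that the algorithm alternates queries with fixed unitaries on a space $\mc H$, and ends with a projective measurement $(M_c)_{c\in C}$. Its state after $t$ queries, viewed as a function of $f$, is a unit vector $\psi_t\in\mc H\otimes\mc F$. We have $\psi_0\in\mc H\otimes\chi_\emptyset$ and $\psi_{t+1}=U_{t+1}O\psi_t$, where $U_{t+1}$ acts only on $\mc H$ and the unitary $O$ applies the oracle for $f$ to $\psi_t(f)$. We use two properties of $O$.
\begin{enumerate}
\item[(i)] It commutes with multiplication by any scalar function of $f$.
\item[(ii)] It maps $\mc H\otimes\chi_Z$ into the sum of the spaces $\mc H\otimes\chi_{Z'}$ with $|Z\triangle Z'|\le1$. Indeed, on the subspace where the query register holds $z$, it depends on $f$ only through $f(z)$.
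\end{enumerate}

For $c\in C$, let $\Pi_c^{\le d}$ project onto the span of the $\chi_Z$ with $|Z\cap c|\le d$, and define $\Pi_c^{>d}$ and $\Pi_c^{\ge d}$ in the same way. By (ii), $\psi_t=\sum_{|Z|\le t}v_Z\otimes\chi_Z$ for some $v_Z\in\mc H$. With $L=L_C(d,T)$, it follows that for $t\le T$,
\begin{equation}\label{eq:few}
\sum_{c\in C}\|\Pi_c^{\ge d}\psi_t\|^2=\sum_Z\|v_Z\|^2\,|\{c\in C:|c\cap Z|\ge d\}|\le L.
\end{equation}
Let $G_c$ be multiplication by the indicator of the event $(f(i,c_i))_i\in W$. Both $G_c$ and $\Pi_c^{\le d}$ act only on the tensor factor of $\mc F$ that belongs to the $m$ sites of $c$. So~\eqref{eq:omega} says that
\[
\|G_c\Pi_c^{\le d}\|=\delta:=\sqrt{\omega_d(W)}.
\]
Define
\[
A_c:=G_c\Pi_c^{>d}=G_c-G_c\Pi_c^{\le d},\qquad\Phi(\psi):=\Big(\sum_{c\in C}\|A_c\psi\|^2\Big)^{1/2}.
\]
By (i) and the second expression for $A_c$, the commutator $A_cO-OA_c$ has norm at most $2\delta$. By (ii) and the first expression, both $A_cO$ and $OA_c$ vanish on $\mc H\otimes\chi_Z$ when $|Z\cap c|<d$. Together these give
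\[
\|(A_cO-OA_c)\psi\|\le2\delta\,\|\Pi_c^{\ge d}\psi\|\qquad\text{for all }\psi.
\]
The unitaries $U_t$ commute with every $A_c$. So the triangle inequality and~\eqref{eq:few} give
\[
\Phi(\psi_{t+1})=\Phi(O\psi_t)\le\Big(\sum_c\|OA_c\psi_t\|^2\Big)^{1/2}+2\delta\Big(\sum_c\|\Pi_c^{\ge d}\psi_t\|^2\Big)^{1/2}\le\Phi(\psi_t)+2\delta\sqrt L.
\]
As $\Phi(\psi_0)=0$, we get $\Phi(\psi_T)\le2T\delta\sqrt L$. The projectors $M_c$ act only on $\mc H$, so the square root of the success probability is
\begin{align*}
\Big(\sum_c\|M_cG_c\psi_T\|^2\Big)^{1/2}
&\le\Big(\sum_c\|M_cA_c\psi_T\|^2\Big)^{1/2}+\Big(\sum_c\|G_c\Pi_c^{\le d}M_c\psi_T\|^2\Big)^{1/2}\\
&\le\Phi(\psi_T)+\delta\le\big(1+2T\sqrt L\big)\delta.\qedhere
\end{align*}
\end{proof}

\subsection{An Uncertainty Principle}
Next we bound $\omega_d(W)$ when $W$ asks for more than the semicircle law.

\begin{lemma}\label{lem:uncertainty}
Let $0<\alpha<1-\rho$ and $\eps\in(0,1)$, and put $u=\SCL_\rho'(\alpha)>0$. If $d\le\alpha m$ and every $w\in W$ has $|w|\ge(\SCL_\rho(\alpha)+\eps)m$, then
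\[
\omega_d(W)\le\exp\Big(-\frac{\eps^2m}{4(1+u)^2}\Big).
\]
\end{lemma}
\begin{proof}
Consider the two-dimensional $L^2$ space of one Bernoulli$(\rho)$ bit. Let $P$ be multiplication by the bit, and let $N$ project onto the functions of mean zero. The function
\[
\varphi(x)=\big(\sqrt{\rho(1-x)}+\sqrt{(1-\rho)x}\,\big)^2=\rho+(1-2\rho)x+2\sqrt{\rho(1-\rho)x(1-x)}
\]
is concave on $[0,1]$ and agrees with $\SCL_\rho$ on $[0,1-\rho]$. A unit vector $v$ with $\langle v,Nv\rangle=x$ has $|v(1)|\le\sqrt{1-x}+\sqrt{x(1-\rho)/\rho}$. Hence
\[
\langle v,Pv\rangle=\rho|v(1)|^2\le\varphi(x)\le\varphi(\alpha)+u(x-\alpha).
\]
So every eigenvalue of $P-uN$ is at most $\theta:=\varphi(\alpha)-u\alpha$, and $\theta\ge\varphi(0)>0$.

Let $\lambda=\eps/(4(1+u)^2)$ and $\nu=\lambda(1+u)\le1$. By their power series, both $e^{\lambda P}e^{-\lambda uN}$ and $e^{\lambda(P-uN)}$ are within $e^\nu-1-\nu\le\nu^2$ of $I+\lambda(P-uN)$. Thus
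\[
\|e^{\lambda P}e^{-\lambda uN}\|\le e^{\lambda\theta}+2\nu^2\le e^{\lambda\theta+2\nu^2}.
\]
On $m$ bits, let $\mathbf P$ and $\mathbf N$ be the sums of the $m$ copies of $P$ and of $N$. Then $\mathbf P$ multiplies by the Hamming weight. The polynomials of degree at most $d$ form the sum of the eigenspaces of $\mathbf N$ with eigenvalue at most $d$; let $\Pi^{\le d}$ project onto them. Since $e^{\lambda\mathbf P}e^{-\lambda u\mathbf N}$ is the $m$-th tensor power of $e^{\lambda P}e^{-\lambda uN}$,
\begin{align*}
\sqrt{\omega_d(W)}=\|\one_W\Pi^{\le d}\|
&\le\|\one_We^{-\lambda\mathbf P}\|\cdot\|e^{\lambda\mathbf P}e^{-\lambda u\mathbf N}\|\cdot\|e^{\lambda u\mathbf N}\Pi^{\le d}\|\\
&\le\exp\Big(m\big(-\lambda(\varphi(\alpha)+\eps)+\lambda\theta+2\nu^2+\lambda u\alpha\big)\Big).
\end{align*}
The exponent equals $m(-\lambda\eps+2\nu^2)=-\eps^2m/(8(1+u)^2)$.
\end{proof}

\subsection{Classical Algorithms}
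\begin{lemma}\label{lem:classical}
Let $1\le d\le\alpha m$ be an integer, where $\alpha<1$. On random lists, a classical algorithm with $T$ queries outputs a codeword of $C$ with satisfaction ratio at least $\rho+(1-\rho)\alpha+\eps$ with probability at most $L_C(d,T+m)\,e^{-2\eps^2m}$.
\end{lemma}
\begin{proof}
We may assume that the algorithm is deterministic and, with $m$ more queries, that it queries every site of its output. Number the codewords in the order in which they reach $d$ queried sites, breaking ties by a fixed rule. At most $L_C(d,T+m)$ codewords receive a number, and the output is one of them. When the $j$-th receives its number, the bits at its other $m-d$ sites are independent of the transcript. It therefore satisfies at most $d+\operatorname{Bin}(m-d,\rho)$ constraints, and this variable has mean at most $(\rho+(1-\rho)\alpha)m$. Apply Hoeffding's inequality and sum over $j$.
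\end{proof}

\section{Controlling List Recovery}

\subsection{Explicit Points}
\begin{theorem}\label{thm:LR}
Fix $\eta\in(0,1)$ and a prime $p$. For large $m$, one can construct in time $\poly(m)$ a finite field $K$ of characteristic $p$ and distinct points $a_1,\dots,a_m\in K$ such that $m^2\le\log_2|K|\le\poly(m)$ and the following hold for all $1\le k\le m$.
\begin{enumerate}
\item[(a)] For $2\le T\le e^{\sqrt m}$, we have $L_{\RS(a,k)}(k+\eta m,T)\le\exp\big(O_\eta(\log^2T\,\log m)\big)$.
\item[(b)] Given $y\in K^m$, the words of $\RS(a,k)$ that agree with $y$ in at least $k+\eta m$ places can be listed deterministically in time $\poly(m)$.
\end{enumerate}
\end{theorem}

\paragraph{The construction.}
Let $J=\lceil4/\eta\rceil$, and partition $[m]$ into blocks $I_1,\dots,I_J$ of size at most $\eta m/2$. Let $F$ be the smallest field of characteristic $p$ with at least $m$ elements, and pick distinct $u_1,\dots,u_m\in F$. Choose distinct primes $r_1,\dots,r_J\in[4m^2,8m^2]$. Let $\theta_b$ have degree $r_b$ over $F$, and set
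\[
K=F(\theta_1,\dots,\theta_J),\qquad K_b=F(\theta_{b'}:b'\ne b),\qquad a_i=\theta_b+u_i\quad(i\in I_b).
\]
Shoup's algorithm~\cite{Sho} constructs an extension of any given degree deterministically, in polynomial time when the characteristic is fixed. The degrees $r_b$ are coprime, so $K$ is the tensor product over $F$ of the fields $F(\theta_b)$, and $[K:K_b]=r_b$. The points are distinct, since points in different blocks have different degrees over $F$.

When a block $b$ is fixed, write $r=r_b$. Expand $Q\in K[X]$ as $\sum_{j<r}\theta_b^jQ_j$ with $Q_j\in K_b[X]$, and put $\bQ=(Q_0,\dots,Q_{r-1})$. We use two properties.
\begin{enumerate}
\item[(P1)] If $i\notin I_b$, then $a_i\in K_b$. So $Q(a_i)=y$ means that $\bQ(a_i)$ is the coordinate vector $\mathbf y\in K_b^r$ of $y$.
\item[(P2)] If $i\in I_b$, then $a_i$ has $r\ge4m^2$ distinct conjugates over $K_b$.
\end{enumerate}

Fix a set $Z$ of at most $T$ sites. Let $\mc L$ be the set of polynomials of degree less than $k$ that pass through at least $k+\eta m$ of them. Each $Q\in\mc L$ passes through at least $k+\eta m/2$ sites of $Z$ outside any one block. For $\mc M\subseteq\mc L$ and $D\ge0$, let $h_{b,D}(\mc M)$ be the rank over $K_b(X)$ of the matrix that has a row for each $Q\in\mc M$, listing all monomials of degree at most $D$ in $Q_0,\dots,Q_{r-1}$. This Hilbert function is monotone in $\mc M$ and in $D$, and it is positive when $\mc M\ne\emptyset$.

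\begin{lemma}\label{lem:hilbert}
Let $t=\lceil(3/\eta)(\log_2T+2)\rceil$. Then $h_{b,D}(\mc L)\le(r_bD+1)^{3t}$ for all $b$ and $D$.
\end{lemma}
\begin{proof}
Let $\mu=\lceil(1-\eta/3)t\rceil$, so that $2^{t-\mu}>T$. Choose any $3t$ of the variables $Y_0,\dots,Y_{r-1}$. We look for a nonzero homogeneous multilinear polynomial $\Psi$ of degree $t$ in these variables, over $K_b$, that vanishes to order $\mu$ at $\mathbf y$ for every $(i,y)\in Z$. There are $\binom{3t}t$ unknown coefficients. A translate of $\Psi$ is multilinear, so the number of linear conditions for each site is at most
\[
\sum_{j<\mu}\binom{3t}j\le\binom{3t}\mu\le2^{\mu-t}\binom{3t}t<\frac1T\binom{3t}t.
\]
Here we used $\binom{3t}{j+1}\ge2\binom{3t}j$ for $j<t$. So $\Psi$ exists. For $Q\in\mc L$, the polynomial $\Psi(\bQ)$ has degree less than $tk$. By (P1), its number of roots, with multiplicity, is at least
\[
\mu(k+\eta m/2)\ge(1-\eta/3)(1+\eta/2)\,tk\ge tk.
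\]
Hence $\Psi(\bQ)=0$.

Order the monomials by degree and then lexicographically. A monomial involving at least $3t$ variables is divisible by the leading monomial of one of the polynomials $\Psi$. Its column is therefore a linear combination of earlier columns. So the rank is at most the number of monomials of degree at most $D$ that involve fewer than $3t$ variables, which is at most $(rD+1)^{3t}$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $1\le D\le m$, $i\in I_b$ and $y\in K$. Split $\mc M\subseteq\mc L$ into $\mc M_0=\{Q\in\mc M:Q(a_i)=y\}$ and $\mc M_1=\mc M\setminus\mc M_0$. Then
\[
h_{b,D-1}(\mc M_0)+h_{b,D-1}(\mc M_1)\le\tfrac43\,h_{b,D}(\mc M).
\]
\end{lemma}
\begin{proof}
Take any one of these matrices, let $h$ be its rank, and let $h^*$ be its rank over $K$ after substituting $X=a_i$. Then $h^*\le h$. A nonzero $h\times h$ minor lies in $K_b[X]$ and has degree at most $hm^2$. By Fact~\ref{fact:det} it vanishes to order at least $h-h^*$ at $a_i$, and hence at each conjugate of $a_i$. By (P2), $4m^2(h-h^*)\le hm^2$, so $h^*\ge\frac34h$.

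Now $h^*_{b,D}(\mc M)$ is the dimension of the space of functions $Q\mapsto\Psi(\bQ(a_i))$ on $\mc M$, where $\Psi\in K[Y_0,\dots,Y_{r-1}]$ has degree at most $D$. Restriction to $\mc M_0$ has rank $h^*_{b,D}(\mc M_0)$. The polynomial $\ell=\sum_j\theta_b^jY_j-y$ gives the function $Q(a_i)-y$, which vanishes exactly on $\mc M_0$. So the multiples of $\ell$ give a subspace of the kernel of dimension $h^*_{b,D-1}(\mc M_1)$. Therefore
\[
h^*_{b,D}(\mc M)\ge h^*_{b,D}(\mc M_0)+h^*_{b,D-1}(\mc M_1),
\]
and the lemma follows from $\frac34h\le h^*\le h$ and monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LR}]
(a) Put $h_D(\mc M)=\prod_bh_{b,D}(\mc M)$. We show by induction on $D\le m$ that
\begin{equation}\label{eq:tree}
h_D(\mc M)<(3/2)^D\quad\Longrightarrow\quad|\mc M|\le(T+1)^D.
\end{equation}
For $D=0$, the hypothesis forces $\mc M=\emptyset$. For $D\ge1$, each site of $Z$ splits $\mc M$ in two. By Lemma~\ref{lem:split} and monotonicity, one of the parts, $\mc M'$, has $h_{D-1}(\mc M')\le\frac23h_D(\mc M)$. Choose one such part for each site and call it light. Two polynomials that lie in no light part pass through the same sites of $Z$. They then agree in at least $k$ places, so they are equal. Hence $|\mc M|\le1+T(T+1)^{D-1}\le(T+1)^D$.

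By Lemma~\ref{lem:hilbert}, $h_D(\mc L)\le(8m^3+1)^{3tJ}$ for $D\le m$. This is less than $(3/2)^D$ for some $D=O_\eta(\log T\log m)$, and this $D$ is at most $m$. Now apply~\eqref{eq:tree}.

(b) Let $\Delta=\lfloor\eta m/2\rfloor$. For each block $b$, consider all tuples $(A,A_0,\dots,A_{r-1})$ over $K_b[X]$ with $\deg A<\Delta+k$ and $\deg A_j\le\Delta$ such that
\[
A(a_i)+\sum_jA_j(a_i)(\mathbf y_i)_j=0\qquad\text{for all }i\notin I_b.
\]
By (P1) and counting roots, every polynomial that we must list satisfies $A+\sum_jA_jQ_j=0$. Linear algebra over $F$ finds, in polynomial time, the affine space $\mc A$ of all $Q$ of degree less than $k$ that satisfy these identities for all tuples and all blocks.

For a nonempty $F$-affine space with direction space $\mc U$, define its $b$-rank as the dimension of the $K_b(X)$-span of $\{\bQ:Q\in\mc U\}$. Let $\sigma=\lceil2/\eta\rceil$. Since $\sigma(\Delta+1)>m$, any $\sigma$ indices $j$ support a nonzero tuple with $A=0$. So each $b$-rank of $\mc A$ is less than $\sigma$.

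Let $i\in I_b$, and take an affine subspace of $\mc A$ on which $Q(a_i)$ is not constant. We claim that its slice $Q(a_i)=y_i$, if nonempty, has smaller $b$-rank. Otherwise, let $Q$ be in the direction space of the subspace. Cramer's rule gives $gQ=\sum_lg_lQ^{(l)}$, where $Q^{(l)}(a_i)=0$, the $g,g_l$ lie in $K_b[X]$, and $g\ne0$ has degree at most $\sigma k<4m^2$. By (P2), $g(a_i)\ne0$. So $Q(a_i)=0$ on the whole direction space, a contradiction.

The decoder starts from $\mc A$. If the current space is a point, it tests that point. Otherwise it recurses on the nonempty slices $Q(a_i)=y_i$, over all $i$ for which $Q(a_i)$ is not constant. The depth is at most $J\sigma=O(1)$, so the time is polynomial. If the current space contains a wanted polynomial and is not a point, then one of the $k$ or more agreement positions of that polynomial is not constant on the space. So every wanted polynomial is reached.
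\end{proof}

\subsection{Typical Points over Prime Fields}
Fix $\eta\in(0,1)$, and put $L_0=e^{\eta^2m/100}$. We first take the evaluation points to be indeterminates $x_1,\dots,x_m$, and we let $K=\mathbb Q(x_1,\dots,x_m)$.

\begin{lemma}\label{lem:generic}
Let $Q\in K[X]$ be a random polynomial of degree less than $k$ that takes at most $L_0$ values. With $\kappa=k+\eta m/2$,
\[
\sum_{i=1}^mH(Q\mid Q(x_i))\le\kappa\,H(Q).
\]
\end{lemma}
\begin{proof}
We may assume $\kappa<m$. We induct on the size of the support $\mc L$ of $Q$. The case of one point is trivial, and after a translation we may assume $0\in\mc L$. We work with vectors $v=(v_P)_{P\in\mc L}$ that have $v_0=0$. Let $\Lambda_i$ be the integer matrix that lists the differences $v_P-v_{P'}$ over all pairs with $P(x_i)=P'(x_i)$.

\emph{Step 1: a dimension inequality.} We find a nonzero $K(X)$-subspace $U$ of such vectors with
\begin{equation}\label{eq:slope}
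\sum_i\rk(\Lambda_i|_U)\le\kappa\dim U.
\end{equation}
For $I\subseteq[m]$, let $\mc S(I,j)$ be the space of vectors $v$ with entries in $K[X]$ of degree at most $j$ such that $\Lambda_iv(x_i)=0$ for all $i\in I$. Let $U(I,j)$ be its $K(X)$-span, and let $w_j=\dim U([m],j)$. The vector with $v_P=P$ shows that $w_k\ge1$, and always $w_j\le L_0$. So for some $j$ with $k\le j\le k+\eta m/4$,
\[
w_{j+1}\le L_0^{4/(\eta m)}w_j\le(1+\eta/4)\,w_j.
\]
Let $U=U([m],j)$, and let the columns of a matrix $M$ be a basis of $U$ chosen from $\mc S([m],j)$.

Fix $i$, and let $U'=U([m]\setminus\{i\},j)\supseteq U$. Multiplying by $X-x_i$ shows that $\dim U'\le w_{j+1}$. The equations defining $\mc S([m]\setminus\{i\},j)$ do not involve $x_i$. So $U'$ has a polynomial basis matrix $M'$ that does not involve $x_i$ either, and substituting $X=x_i$ preserves the ranks of $M'$ and $\Lambda_iM'$. Substitution cannot increase the rank of $[M'\ M]$. It follows that the columns of $M(x_i)$ lie in the column span of $M'(x_i)$. They also lie in $\ker\Lambda_i$, so
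\[
\rk M(x_i)\le\dim U'-\rk(\Lambda_i|_{U'})\le w_{j+1}-\rk(\Lambda_i|_U).
\]
A nonzero maximal minor of $M$ has degree at most $jw_j$, so Fact~\ref{fact:det} gives $\sum_i(w_j-\rk M(x_i))\le jw_j$. Hence
\[
\sum_i\rk(\Lambda_i|_U)\le jw_j+m(w_{j+1}-w_j)\le\kappa w_j.
\]

\emph{Step 2: from dimension to entropy.} Replace $U$ by a nonzero subspace of least dimension that satisfies~\eqref{eq:slope}. Let $V$ be the dual space of $U$, and let $\pi_i$ restrict functionals to $U\cap\ker\Lambda_i$. A nonzero subspace $V'\subseteq V$ is the annihilator of some $U''\subsetneq U$. By minimality,
\[
\sum_i\dim(V'\cap\ker\pi_i)=\sum_i\big(\rk(\Lambda_i|_U)-\rk(\Lambda_i|_{U''})\big)\le\kappa\dim V'.
\]
So Lemma~\ref{lem:BL} applies with all $s_i=1/(m-\kappa)$. Let $Y\in V$ be the random functional $v\mapsto v_Q$. Since $\pi_iY$ is determined by $Q(x_i)$, we obtain
\[
\sum_iH(Y\mid Q(x_i))\le\sum_iH(Y\mid\pi_iY)\le\kappa H(Y).
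\]
The variable $Y$ is not constant, because it is zero when $Q=0$ and $U\ne0$. So the induction hypothesis applies to $Q$ conditioned on each value of $Y$, and gives $\sum_iH(Q\mid Y,Q(x_i))\le\kappa H(Q\mid Y)$. Adding the two inequalities proves the lemma.
\end{proof}

\begin{lemma}\label{lem:primeLR}
Let $m$ be large and let $p\ge2^{2^m}$ be prime. All but a $p^{-1/2}$ fraction of $a\in\F_p^m$ have distinct entries and satisfy
\[
L_{\RS(a,k)}(k+\eta m,T)\le(2T)^{2/\eta}\qquad\text{for all }1\le k\le m\text{ and }1\le T\le e^{\eta^3m/300}.
\]
\end{lemma}
\begin{proof}
A \emph{pattern} consists of integers $k\le m$ and $L\le L_0$ together with $m$ partitions of $[L]$. It defines a linear system in the coefficients of polynomials $P_1,\dots,P_L$ of degree less than $k$: we require $P_u(x_i)=P_v(x_i)$ whenever $u$ and $v$ lie in the same part of the $i$-th partition. For each pattern, fix a nonzero minor $g\in\mathbb Z[x_1,\dots,x_m]$ of largest order, with $g=1$ if the rank is zero. The matrix entries are $0$ or $\pm x_i^j$. So $g$ has degree at most $L_0m^2$, and its coefficients are at most $(Lm)!<p$ in absolute value. In particular, $g$ is nonzero modulo $p$. There are at most $mL_0^{1+L_0m}$ patterns. By the Schwartz--Zippel lemma, all but a $p^{-1/2}$ fraction of $a$ have distinct entries and satisfy $g(a)\ne0$ for every pattern. Fix such an $a$.

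Suppose that the bound fails for some $k$, some $T$, and a set $Z$ of at most $T$ sites. Choose $L=\lfloor(2T)^{2/\eta}\rfloor+1\le L_0$ polynomials from the list, and take the pattern that records their coincidences at the $a_i$. Lift to integers the coefficients outside the columns of $g$, and solve for the others by Cramer's rule. This gives a solution of the system over $\mathbb Z[x_1,\dots,x_m,1/g]$ that reduces to the chosen polynomials under $x\mapsto a$. The lifts are therefore distinct and have exactly the same coincidences. So the inequality of Lemma~\ref{lem:generic} holds, at the points $a_i$, for a uniformly random $Q$ among the chosen polynomials.

Let $\beta_i=\Pr[(i,Q(a_i))\in Z]$, so that $\sum_i\beta_i\ge k+\eta m$. Conditioning on whether this event holds gives $H(Q(a_i))\le\log(2T)+(1-\beta_i)\log L$. Hence
\[
(k+\eta m)\log L-m\log(2T)\le\sum_iH(Q\mid Q(a_i))\le(k+\eta m/2)\log L.
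\]
This gives $L\le(2T)^{2/\eta}$, a contradiction.
\end{proof}

\section{Proof of Main Results}
Both theorems use the same parameters. Choose $0<\alpha_-<\min\{R,1-\rho\}$ with $\SCL_\rho(\alpha_-)>\SCL_\rho(R)-\eps/2$, and choose $\beta\in(\alpha_-,R)$. Choose $\alpha_+\in(R,1)$ with
\[
\alpha_+\le R+\eps/2\qquad\text{and}\qquad\SCL_\rho(\alpha_+)\le\SCL_\rho(R)+\eps/2,
\]
and with $\alpha_+<1-\rho$ if $R<1-\rho$. Fix $0<\eta<\min\{\alpha_+-R,\,R-\beta\}$, and let $d=\lfloor\alpha_+m\rfloor$. For large $m$,
\begin{equation}\label{eq:slack}
d\ge n+\eta m\qquad\text{and}\qquad(1-\beta)m\ge(m-n)+\eta m.
\end{equation}
Let $C=\RS(a,n)$. If $R\ge1-\rho$, then item~2 holds trivially, since no ratio exceeds $1$. Otherwise, apply Theorem~\ref{thm:general}, and Lemma~\ref{lem:uncertainty} with $\alpha_+$ and $\eps/2$. They give a constant $c_0>0$ such that every quantum algorithm with $T\ge1$ queries satisfies
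\begin{equation}\label{eq:qfinal}
\Pr[s(Q)\ge\SCL_\rho(R)+\eps]\le9T^2L_C(d,T)\,e^{-c_0m}.
\end{equation}
By Lemma~\ref{lem:classical}, every classical algorithm with $T$ queries satisfies
\begin{equation}\label{eq:cfinal}
\Pr[s(Q)\ge\rho+(1-\rho)R+\eps]\le L_C(d,T+m)\,e^{-\eps^2m/2}.
\end{equation}

\subsection{The Explicit Case}
\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Take the field and the points from Theorem~\ref{thm:LR}. Use part (b) with $k=m-n$. By~\eqref{eq:slack}, the vectors of weight at most $\beta m$ in any coset of $C^\perp$ can be listed in polynomial time, and in particular there are polynomially many. So Proposition~\ref{prop:alg} with $\alpha=\alpha_-$ gives $\E[s(Q)]\ge\SCL_\rho(R)-\eps/2$. As $s(Q)\le1$, one run reaches $\SCL_\rho(R)-\eps$ with probability at least $\eps/2$. We make $O(1/\eps)$ runs, score each with $m$ queries, and keep the best. This proves item~1.

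Now let $T\le\exp(c\sqrt{m/\log m})$. Part (a) with $k=n$ and~\eqref{eq:slack} give $L_C(d,T+m)\le\exp(O_\eta(c^2m))$. For small enough $c$, both~\eqref{eq:qfinal} and~\eqref{eq:cfinal} are at most $e^{-cm}$. This proves items~2 and~3.
\end{proof}

\subsection{The Prime Case}
\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Take any tuple $a$ that satisfies the conclusion of Lemma~\ref{lem:primeLR}. With $k=m-n$ and $T=m$, it verifies the hypothesis of Proposition~\ref{prop:alg}, and item~1 follows as above. With $k=n$, it gives $L_C(d,T+m)\le\exp(O_\eta(cm))$ for $T\le e^{cm}$, provided that $c<\eta^3/300$. For small enough $c$, both~\eqref{eq:qfinal} and~\eqref{eq:cfinal} are again at most $e^{-cm}$.
\end{proof}

\end{document}
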